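\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\h}{\mathsf h}
\newcommand{\J}{\mathsf J}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Ent}{\mathbf{Ent}}
\DeclareMathOperator{\Var}{\mathbf{Var}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Stability in LSI on submanifolds and a density gap]{Dimension-free stability in logarithmic Sobolev inequalities on submanifolds and a universal density gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Stability; logarithmic Sobolev inequality; hypercontractivity; minimal submanifold; self-shrinker; density gap.}

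\begin{document}

\begin{abstract}
We prove a sharp stability estimate for the logarithmic Sobolev inequality on Euclidean submanifolds of arbitrary dimension and codimension. With an absolute constant and the optimal exponent $1/2$, the deficit controls both the distance of the function from a Gaussian and the distance of the submanifold from an affine plane. We deduce sharp stability of the hypercontractivity estimate for the Hopf--Lax semigroup on minimal submanifolds. The method also shows that every non-planar self-shrinker or minimal cone, smooth or not, has Gaussian area greater than $1.001$. Thus the density thresholds in the regularity theorems of Allard and White, and the volume gap of Cheng, Li and Yau, can be taken independent of the dimension and the codimension.
\end{abstract}

\maketitle

\section{Introduction}

Once the extremizers of a sharp inequality are known, one asks whether the deficit controls the distance to them, with which exponent, and how the constant depends on the dimension. For the $L^2$-logarithmic Sobolev inequality in $\R^n$, Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} obtained the optimal exponent with a dimension-free constant. Balogh and Krist\'aly \cite{BK} derived stability of Hopf--Lax hypercontractivity from that of the Pr\'ekopa--Leindler inequality, and deduced stability of the $L^p$-logarithmic Sobolev inequality for log-concave functions. The sharp Pr\'ekopa--Leindler estimate required by their scheme is now available with dimensional constants, see Figalli, van Hintum and Tiba \cite{FHT} and Machado and Ramos \cite{MR}. Results under lower curvature bounds are due to Krist\'aly and P\^irvuceanu \cite{KP} and Fathi and Violo \cite{FV}.

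Our goal is to answer these three questions on \emph{Euclidean submanifolds}, where the underlying space is one of the unknowns. A small deficit should now force the submanifold to be nearly flat, although neither symmetry nor a curvature bound is available.

Let $\Sigma$ be a complete, smooth, embedded $n$-dimensional submanifold of $\R^N$ without boundary, $1\le n\le N$. We denote by $\nabla$ its gradient, by $H$ its mean curvature vector, and by $P=P(x)$ the orthogonal projection onto $T_x\Sigma$. We put $P^\perp=\Id-P$ and use the Hilbert--Schmidt norm for matrices and tensors. For $x_0\in\R^N$ and $\tau>0$, let
$$G_{x_0,\tau}(x)=(2\pi\tau)^{-\frac n2}e^{-\frac{|x-x_0|^2}{2\tau}}.$$
Let $\mathcal W(\Sigma)$ be the set of $f\in W^{1,2}(\Sigma)$ with $\|f\|_2=1$, $|H|f\in L^2(\Sigma)$ and $f^2\log f^2\in L^1(\Sigma)$. The logarithmic Sobolev inequality on $\Sigma$ states that
\begin{equation}\label{LSI}
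\int_\Sigma f^2\log f^2\le \frac n2\log\left(\frac{2}{\pi e n}\int_\Sigma\Big(|\nabla f|^2+\frac14|H|^2f^2\Big)\right),\qquad f\in\mathcal W(\Sigma).
\end{equation}
It goes back to Ecker \cite{Ecker}. The sharp constant is due to Brendle \cite{Brendle} for compact $\Sigma$, and to Balogh and Krist\'aly \cite{BKsub} in general. By \cite{BKsub}, equality holds only for Gaussians on planes. For recent sharp Sobolev inequalities in arbitrary codimension, see Case and Mengesha \cite{CM} and Xu and Zhu \cite{XZ}.

We define the \emph{logarithmic Sobolev deficit at scale} $\tau>0$ by
\begin{equation}\label{deficit}
\delta^{\sf LSI}_\tau(f)=\frac\tau2\int_\Sigma\big(4|\nabla f|^2+|H|^2f^2\big)-\int_\Sigma f^2\log f^2-n-\frac n2\log(2\pi\tau).
\end{equation}
Its minimum over $\tau$ is the difference between the two sides of \eqref{LSI}. Given $x_0\in\R^N$ and an orthogonal projection $P_0$ of rank $n$, we set $w=\log(f^2/G_{x_0,\tau})$ on $\{f\ne0\}$ and introduce the \emph{excess}
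$$\mathcal E=w^2+\tau|\nabla w|^2+|P-P_0|^2+\frac1\tau|P_0^\perp(x-x_0)|^2+\frac1\tau|\tau H+P^\perp(x-x_0)|^2 .$$
The first two terms compare $f^2$ with a Gaussian. The next two are the tilt and the height of $\Sigma$ over the plane $x_0+P_0\R^N$. The last is the error in the self-shrinker equation. Our first result is the following.

\begin{theorem}\label{thm-LSI}
There is an absolute constant $C>0$ with the following property. For all $1\le n\le N$, every $\Sigma$ as above, every $f\in\mathcal W(\Sigma)$ and every $\tau>0$, there exist $x_0$ and $P_0$ such that
\begin{equation}\label{stab}
\int_\Sigma\min\{1,\mathcal E\}\,f^2\le C\,\delta^{\sf LSI}_\tau(f).
\end{equation}
In particular, with $\Omega=\{f\neq0,\ \mathcal E\le1\}$,
\begin{equation}\label{stab-L2}
\big\|\,|f|-G_{x_0,\tau}^{1/2}\mathbf 1_\Omega\big\|_2\le \big(C\,\delta^{\sf LSI}_\tau(f)\big)^{\frac12}.
\end{equation}
The power of the deficit in \eqref{stab} is sharp.
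\end{theorem}

The set $\Omega$ is needed because $\Sigma$ may have further sheets on which $f$ vanishes. The truncation in \eqref{stab} is needed already in $\R^n$, as mixtures of two distant Gaussians show. For $\Sigma=\R^n$ and $f\ge0$, our argument reproves the theorem of \cite{DEFFL}, see Remark \ref{rem-flat}. To our knowledge, Theorem \ref{thm-LSI} is the first stability result for \eqref{LSI} in positive codimension, even if dimensional constants are allowed.

We next follow the last implication in the scheme of \cite{BK} backwards. Let $\Sigma$ be connected and minimal, with intrinsic distance $d_\Sigma$, and let
$$\mathbf Q_tg(x)=\inf_{y\in\Sigma}\Big\{g(y)+\frac{d_\Sigma^2(x,y)}{2t}\Big\}$$
be the Hopf--Lax semigroup. For $0<\alpha<\beta$ and $\lambda=\alpha/\beta$, the sharp hypercontractivity estimate of \cite{BKsub} expresses the nonnegativity of the \emph{hypercontractivity deficit}
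$$\delta^{\sf HC}_{t,\alpha,\beta}(g)=\Big(\frac{\beta-\alpha}{2\pi t}\Big)^{\frac n2(1-\lambda)}\lambda^{\frac n2(1+\lambda)}\,\frac{\|e^g\|_\alpha^\alpha}{\|e^{\mathbf Q_tg}\|_\beta^\alpha}-1 .$$

\begin{theorem}\label{thm-HC}
There is an absolute constant $C>0$ with the following property. Let $\Sigma$ be connected and minimal, and assume that the intrinsic balls of radius $r$ about some point have volume $e^{O(r^2)}$ as $r\to\infty$. Let $t>0$, $0<\alpha<\beta$ and $\tau=\frac{\beta t}{\alpha(\beta-\alpha)}$. Then every Borel function $g:\Sigma\to\R$ with $e^g\in L^\alpha(\Sigma)$ satisfies
\begin{equation}\label{stab-HC}
\inf_{x_0\in\R^N,\ \Omega\subset\Sigma}\ \int_\Sigma\Big|\frac{e^{\alpha g}}{\|e^g\|_\alpha^\alpha}-G_{x_0,\tau}\mathbf 1_\Omega\Big|\le C\left(\frac{\delta^{\sf HC}_{t,\alpha,\beta}(g)}{1-\alpha/\beta}\right)^{\frac12}.
\end{equation}
\end{theorem}

When $\Sigma=\R^n$, one can take $\Omega=\R^n$ at the cost of a factor $2$, and the quadratic test functions of \cite{BK} show that the exponent $\frac12$ is sharp. Thus \eqref{stab-HC} extends to minimal submanifolds the case $p=2$ of the estimate proposed in \cite[\S6.1]{BK}.

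The absence of dimensional constants has a geometric consequence. By a \emph{self-shrinker} we mean a nonzero rectifiable $n$-varifold $V$ in $\R^N$, with multiplicity $\theta\ge1$ almost everywhere, whose first variation is given by the mean curvature $H=-P^\perp x$. Stationary integral cones are examples. The \emph{Gaussian area} of $V$ is
$$\Theta(V)=\int G_{0,1}\dd\|V\|;$$
for a cone it equals the density at the vertex. If $V$ is supported in an $n$-dimensional linear subspace, it is a constant multiple of that subspace by the constancy theorem, and we call it \emph{planar}.

The regularity theorems of Allard \cite{Allard}, Brakke \cite{Brakke} and White \cite{White} rest on a gap between the Gaussian areas of planes and of singularity models, with a size depending on $n$ and $N$. For cones over smooth minimal submanifolds of spheres, Cheng, Li and Yau \cite{CLY} found an explicit gap, which tends to zero rapidly as $n\to\infty$. The dimension-free bounds known to us concern hypersurfaces and require further hypotheses. Colding, Ilmanen, Minicozzi and White \cite{CIMW} proved $\Theta>\sqrt2$ for smooth closed embedded self-shrinkers, and Ilmanen and White \cite{IW} proved it for topologically nontrivial area-minimizing cones with an isolated singularity. We obtain a gap with no such restrictions.

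\begin{theorem}\label{thm-gap}
For all $1\le n<N$, every non-planar $n$-dimensional self-shrinker $V$ in $\R^N$ satisfies
$$\Theta(V)>1.001.$$
\end{theorem}

\begin{corollary}\label{cor}
The following hold in every dimension and codimension.
\begin{itemize}
\item[(i)] A closed, connected, minimally immersed $k$-dimensional submanifold of a unit sphere which is not totally geodesic has volume greater than $1.001\,\mathrm{vol}(\mathbb S^k)$.
\item[(ii)] An integral $n$-varifold with mean curvature in $L^p_{\rm loc}$, $p>n$, is a $C^1$ submanifold near every point of its support at which the density is at most $1.001$.
\item[(iii)] At the first singular time of the mean curvature flow of a closed submanifold, every singular point has Gaussian density greater than $1.001$.
\end{itemize}
\end{corollary}

Our starting point is to run the heat flow of the \emph{ambient} space from the singular measure $f^2\mathrm{vol}_\Sigma$. This proves \eqref{LSI} with a remainder, which says that $P$ and the field $x+H+\nabla\log f^2$ are close to functions of small Dirichlet energy. In $\R^n$, this is the method of Stam \cite{Stam} and Carlen \cite{Carlen}; related remainders appear in Eldan, Lehec and Shenfeld \cite{ELS}. The projection $P$ enters in the same way as the Stein kernel in Ledoux, Nourdin and Peccati \cite{LNP}. The measure need not satisfy a Poincar\'e inequality, but a substitute follows by applying the logarithmic Sobolev inequality to its pieces. For Theorem \ref{thm-gap} we use the remainder twice. It first shows that a non-planar self-shrinker with $\Theta$ near $1$ is very thin in some direction. We then perturb the measure by the normalized coordinate in that direction, and reach a contradiction.

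Section \ref{section-2} contains the remainder estimate and the localization argument. Theorems \ref{thm-LSI}, \ref{thm-HC} and \ref{thm-gap} are proved in Sections \ref{section-3}, \ref{section-4} and \ref{section-5}. Section \ref{section-6} lists two open questions. A small-time entropy bound and two elementary inequalities are left to the Appendix. Throughout, $C$ denotes an absolute constant that may change from line to line.

\section{Preliminaries: the deficit of a rectifiable measure}\label{section-2}

Let $\mu=\rho\,\mathcal H^n|_M$ be a probability measure on $\R^N$, where $M$ is countably $n$-rectifiable. We write $P$ for the projection onto the approximate tangent plane, $\nabla$ for the tangential gradient and $D$ for the derivative in $\R^N$; see Simon \cite{Simon}. We call $\mu$ \emph{admissible} if all its moments are finite and there is $s_\mu\in L^2(\mu;\R^N)$ such that
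\begin{equation}\label{IBP}
\int\nabla\varphi\dd\mu=\int\varphi\,s_\mu\dd\mu\qquad\text{for all }\varphi\in C_c^1(\R^N).
\end{equation}
A map on $\R^N$ is \emph{tame} if its Lipschitz constant on $B(0,r)$ is bounded by a polynomial in $r$. Relation \eqref{IBP} extends to tame $\varphi$ by cutting off and mollifying, since the tangential gradients of the mollifications converge weakly-$*$ on each of the $C^1$ submanifolds covering $M$. In particular,
\begin{equation}\label{moments}
\int s_\mu\dd\mu=0,\qquad\int s_\mu\otimes x\dd\mu=\int P\dd\mu .
\end{equation}
We set $v_\mu=x-s_\mu$ and
$$\J(\mu)=\int|s_\mu|^2\dd\mu,\qquad \h(\mu)=-\int\log\rho\dd\mu,\qquad \delta(\mu)=\frac12\J(\mu)+\h(\mu)-n-\frac n2\log(2\pi).$$
Here $\h(\mu)\in(-\infty,+\infty]$ by Proposition \ref{prop-small}. Expanding the square and using \eqref{moments}, we get for every $x_0\in\R^N$
\begin{equation}\label{gauss-form}
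\delta(\mu)=\frac12\int|v_\mu-x_0|^2\dd\mu-\int\log\frac{\rho}{G_{x_0,1}}\dd\mu .
\end{equation}
If $f\in C_c^\infty(\Sigma)$ and $\|f\|_2=1$, the divergence theorem shows that $\mu=f^2\mathrm{vol}_\Sigma$ is admissible, with $s_\mu=-H-2\nabla f/f$ and $\delta(\mu)=\delta_1^{\sf LSI}(f)$.

\subsection{A remainder term}

\begin{proposition}\label{prop-rem}
For every admissible $\mu$ there are smooth maps $g_t:\R^N\to\R^N$, $t>0$, such that $g_t$ and $A_t=\Id+tDg_t$ are tame and
\begin{equation}\label{rem}
\delta(\mu)\ge\frac12\int_0^\infty\!\!\int\Big(|v_\mu-g_t|^2+\frac1t|P-A_t|^2+\frac12|DA_t|^2\Big)\dd\mu\,\frac{\mathrm dt}{(1+t)^2}.
\end{equation}
In particular $\delta(\mu)\ge0$. Moreover,
\begin{equation}\label{tang}
t|\nabla g_t|\le|P-A_t|\qquad\mu\text{-a.e.}
\end{equation}
\end{proposition}

\begin{proof}
Let $X$ have law $\mu$, let $Z$ be an independent standard Gaussian vector in $\R^N$, and let $p_t$ be the density of $Y=X+\sqrt tZ$. Put $S_t=-D\log p_t$ and
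$$W=\frac{s_\mu+\sqrt t\,PZ}{1+t}+\frac{P^\perp Z}{\sqrt t},$$
where $s_\mu$ and $P$ are evaluated at $X$. For $U\in C_c^\infty(\R^N;\R^N)$, relation \eqref{IBP} in the variable $X$ and Gaussian integration by parts in $Z$ give
$$\E\langle W,U(Y)\rangle=\E\,\mathrm{tr}\Big[\Big(\frac{P+tP}{1+t}+P^\perp\Big)DU(Y)\Big]=\E\,\mathrm{div}\,U(Y)=\E\langle S_t(Y),U(Y)\rangle .$$
Hence $S_t(Y)=\E[W\,|\,Y]$. Let $\tilde g_t(y)=y-(1+t)S_t(y)$ and
$$R_t=(1+t)(W-S_t(Y))=\tilde g_t(X+\sqrt tZ)-v_\mu+\frac{P^\perp Z}{\sqrt t}.$$
Since $W-S_t(Y)$ is orthogonal to $S_t(Y)$,
\begin{equation}\label{fisher}
\E|S_t(Y)|^2=\frac{\J(\mu)+nt}{(1+t)^2}+\frac{N-n}t-\frac{\E|R_t|^2}{(1+t)^2}.
\end{equation}

Consider the mutual information of $X$ and $Y$,
\begin{equation}\label{info}
\mathcal I(t)=-\int_{\R^N}p_t\log p_t-\frac N2\log(2\pi et)\ge0 .
\end{equation}
De Bruijn's identity \cite{Stam} states that $2\mathcal I'(t)=\E|S_t(Y)|^2-N/t$. We insert \eqref{fisher}, integrate over $[\varepsilon,T]$, discard $\mathcal I(T)\ge0$ and let $T\to\infty$. This gives
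$$\mathcal I(\varepsilon)\ge\frac n2\log\frac{1+\varepsilon}{\varepsilon}-\frac{\J(\mu)-n}{2(1+\varepsilon)}+\frac12\int_\varepsilon^\infty\frac{\E|R_t|^2}{(1+t)^2}\dd t .$$
By Proposition \ref{prop-small}, $\limsup_{\varepsilon\to0}\big(\mathcal I(\varepsilon)+\frac n2\log(2\pi e\varepsilon)\big)\le\h(\mu)$. Therefore
\begin{equation}\label{rem0}
\delta(\mu)\ge\frac12\int_0^\infty\frac{\E|R_t|^2}{(1+t)^2}\dd t .
\end{equation}

We have $tS_t(y)=\E[y-X\,|\,Y=y]$. If $\mu(B(0,r))\ge\frac12$, Jensen's inequality yields
$$e^{t|S_t(y)|^2/2}\le\Big(\int e^{-|y-x|^2/(2t)}\dd\mu(x)\Big)^{-1}\le2e^{(|y|+r)^2/(2t)} .$$
So $\tilde g_t$ grows at most linearly, and so do the smooth map $g_t(x)=\E\,\tilde g_t(x+\sqrt tZ)$ and all its derivatives. For fixed $X$, the first three Hermite coefficients of $R_t$ in the variable $Z$ are
$$\E_ZR_t=g_t-v_\mu,\qquad \E_Z[R_t\otimes Z]=\frac{A_t-P}{\sqrt t},\qquad \E_Z[R_t\otimes(Z\otimes Z-\Id)]=tD^2g_t=DA_t .$$
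Bessel's inequality and \eqref{rem0} now imply \eqref{rem}. Finally, $(A_t-P)P=t(Dg_t)P$, which gives \eqref{tang}.
\end{proof}

\subsection{Localization}
Let $\chi$ be tame, with $\chi s_\mu\in L^2(\mu)$ and $m=\int\chi^2\dd\mu>0$. Applying \eqref{IBP} to $\chi^2\varphi$, we see that $\mu^\chi=\chi^2\mu/m$ is admissible, with
\begin{equation}\label{score}
s_{\mu^\chi}=s_\mu-2\nabla\chi/\chi,\qquad v_{\mu^\chi}=v_\mu+2\nabla\chi/\chi .
\end{equation}
We write $\Ent_\mu(\chi^2)=\int\chi^2\log(\chi^2/m)\dd\mu\ge0$.

Assume now that $\delta(\mu)<\infty$. Let $(\chi_y)$ be a measurable family of bounded tame functions, indexed by a finite set or by a Euclidean space, such that $\int\chi_y^2\dd y=1$, $\int\chi_y\nabla\chi_y\dd y=0$ and $\iint|\nabla\chi_y|^2\dd y\dd\mu<\infty$. With $m_y=\int\chi_y^2\dd\mu$ we have
$$m_y\J(\mu^{\chi_y})=\int|\chi_ys_\mu-2\nabla\chi_y|^2\dd\mu,\qquad m_y\h(\mu^{\chi_y})=-\int\chi_y^2\log\rho\dd\mu-\Ent_\mu(\chi_y^2),$$
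where terms with $m_y=0$ are read as zero. Integration in $y$ gives an entropic form of the classical IMS localization formula:
\begin{equation}\label{IMS}
\int m_y\,\delta(\mu^{\chi_y})\dd y+\int\Ent_\mu(\chi_y^2)\dd y=\delta(\mu)+2\iint|\nabla\chi_y|^2\dd y\dd\mu .
\end{equation}
Both integrands on the left are nonnegative. The next statement is our substitute for the Poincar\'e inequality.

\begin{proposition}\label{prop-loc}
Let $\mu$ be admissible and let $\Psi:\R^N\to\R^d$ be tame, with
$$\delta(\mu)+\int|\nabla\Psi|^2\dd\mu\le\varepsilon\le\frac1{18}.$$
Then there are $a\in\R^d$ and a tame function $0\le\chi\le1$, vanishing on $\{|\Psi-a|\ge2\}$, such that $\int\chi^2\dd\mu\ge1-9\varepsilon$ and
\begin{equation}\label{loc}
\delta(\mu^\chi)+\int\big(|\Psi-a|^2+|v_{\mu^\chi}-v_\mu|^2\big)\dd\mu^\chi\le C\varepsilon .
\end{equation}
In particular, $\mu^\chi\le2\mu$.
\end{proposition}

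\begin{proof}
We first use \eqref{IMS} with $\chi_y=(2\pi)^{-d/4}e^{-|y-\Psi|^2/4}$, $y\in\R^d$. Since $\int|\nabla\chi_y|^2\dd y=\frac14|\nabla\Psi|^2$, we obtain $\int\Ent_\mu(\chi_y^2)\dd y\le\varepsilon$. As in the cutoff rate bound of information theory, we apply Jensen's inequality with respect to $\mu^{\chi_y}$ and then with respect to $m_y\dd y$:
\begin{align*}
\int\Ent_\mu(\chi_y^2)\dd y&\ge-\int m_y\log\frac{(\int\chi_y\dd\mu)^2}{m_y}\dd y\ge-\log\int\Big(\int\chi_y\dd\mu\Big)^2\dd y\\
&=-\log\iint e^{-|\Psi(x)-\Psi(x')|^2/8}\dd\mu(x)\dd\mu(x').
\end{align*}
Now $-\log u\ge1-u$ and $1-e^{-r/8}\ge\frac19\min\{1,r\}$ for $r\ge0$. Hence, for some $a=\Psi(x')$,
$$\int\min\{1,|\Psi-a|^2\}\dd\mu\le9\varepsilon .$$
Let $\vartheta=\frac\pi2\min\{1,(|\Psi-a|-1)_+\}$ and $\chi=\cos\vartheta$. Then $m=\int\chi^2\dd\mu\ge1-9\varepsilon\ge\frac12$ and $\int\chi^2|\Psi-a|^2\dd\mu\le36\varepsilon$. Formula \eqref{IMS} for the pair $(\cos\vartheta,\sin\vartheta)$ gives $m\,\delta(\mu^\chi)\le5\varepsilon$. By \eqref{score}, $\int\chi^2|v_{\mu^\chi}-v_\mu|^2\dd\mu\le\pi^2\varepsilon$. These bounds prove \eqref{loc}.
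\end{proof}

\section{Proof of Theorem \ref{thm-LSI}}\label{section-3}

After a dilation we may take $\tau=1$. In Steps 1--3 we assume that $f\in C_c^\infty(\Sigma)$, and we write $\mu=f^2\mathrm{vol}_\Sigma$, $v=v_\mu$ and $\delta=\delta(\mu)$. The left side of \eqref{stab} is at most $1$, so we may assume that $\delta$ is below any given absolute constant.

\textbf{Step 1:} \textit{choice of $x_0$ and $P_0$.}
Since $\frac12\int_1^2(1+t)^{-2}\dd t=\frac1{12}$, the inner integral in \eqref{rem} is at most $12\delta$ for some $t\in[1,2]$. By \eqref{tang}, the map $\Psi=(g_t,A_t)$ satisfies
$$\int|(v,P)-\Psi|^2\dd\mu\le24\delta,\qquad\int|\nabla\Psi|^2\dd\mu\le24\delta .$$
Proposition \ref{prop-loc} provides $a$, $\chi_1$ and $\mu_1=\mu^{\chi_1}\le2\mu$ with $\int|(v,P)-a|^2\dd\mu_1\le C\delta$. Let $(x_0,P_0)$ be the value of $(v,P)$ at a point where this integrand does not exceed its mean. Then
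\begin{equation}\label{step1}
\delta(\mu_1)+\int\big(|v-x_0|^2+|P-P_0|^2+|v_{\mu_1}-x_0|^2\big)\dd\mu_1\le C\delta .
\end{equation}
Splitting $v=x+H+\nabla\log f^2$ into tangential and normal parts, we find
\begin{equation}\label{split}
|v-x_0|^2=|\nabla w|^2+|H+P^\perp(x-x_0)|^2 .
\end{equation}
It remains to control $w$ and the height $b(x)=P_0^\perp(x-x_0)$.

\textbf{Step 2:} \textit{$w$ and $b$ are almost constant.}
Choose $k$ so large that $\mu_1(\{w\le4-k\})<\frac12$. The function $w_k=\max\{w,-k\}$ is Lipschitz on the compact support of $f$, and we extend it to a Lipschitz function on $\R^N$. We have $|\nabla b|=|P_0^\perp P|\le|P-P_0|$. Thus, by \eqref{step1} and \eqref{split}, Proposition \ref{prop-loc} applies to $\mu_1$ and $(w_k,b)$ with $\varepsilon=C\delta$. It provides a point $(w_0,b_0)$, a function $\chi_2$ and the measure $\mu_2=\mu_1^{\chi_2}\le2\mu_1$.

The set $\{w\le w_0+2\}$ has $\mu_1$-measure at least $\frac12$, so $w_0-2>-k$. Hence $w_k=w$ wherever $\chi_2\neq0$, and
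\begin{equation}\label{step2}
\delta(\mu_2)+\int\big(|w-w_0|^2+|b-b_0|^2+|v_{\mu_2}-x_0|^2\big)\dd\mu_2\le C\delta .
\end{equation}
Also $\mu_2=\chi^2\mu/m$, where $\chi=\chi_1\chi_2\in[0,1]$ and $m\ge1-C\delta$.

\textbf{Step 3:} \textit{identification of the constants.}
By \eqref{moments}, $\int x\dd\mu_2=\int v_{\mu_2}\dd\mu_2$. So \eqref{step2} gives $|\int b\dd\mu_2|^2\le C\delta$, and then $|b_0|^2\le C\delta$. Next, \eqref{gauss-form} for $\mu_2$ reads
$$\int w\dd\mu_2=\frac12\int|v_{\mu_2}-x_0|^2\dd\mu_2-\delta(\mu_2)-\int\log\frac{\chi^2}m\dd\mu_2 .$$
The last integral lies between $0$ and $-\log m$. Consequently,
\begin{equation}\label{mean-w}
\Big|\int w\dd\mu_2\Big|\le C\delta,
\end{equation}
and $w_0^2\le C\delta$. Together with \eqref{step1}--\eqref{step2}, this gives $\int\mathcal E\dd\mu_2\le C\delta$. Therefore
$$\int\min\{1,\mathcal E\}\dd\mu\le\int(1-\chi^2)\dd\mu+\int\chi^2\mathcal E\dd\mu\le C\delta .$$

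\textbf{Step 4:} \textit{general functions.}
Let $f\in\mathcal W(\Sigma)$. Since $\Sigma$ is complete, cutting off and smoothing gives normalized $f_j\in C_c^\infty(\Sigma)$ with $f_j\to f$ in $W^{1,2}$ and $\delta_1^{\sf LSI}(f_j)\to\delta_1^{\sf LSI}(f)$. The entropies converge by dominated convergence in the first operation, and by the local Sobolev embedding in the second. Let $(x_j,P_j)$ be the parameters found for $f_j$. Along a subsequence, $f_j$ and $\nabla f_j$ converge a.e., $P_j$ converges, and $x_j$ either converges or tends to infinity. In the first case Fatou's lemma gives \eqref{stab}. In the second it gives $1\le C\delta_1^{\sf LSI}(f)$, and \eqref{stab} holds for any parameters. Estimate \eqref{stab-L2} follows because $|1-e^{-w/2}|\le|w|$ for $|w|\le1$.

\textbf{Step 5:} \textit{sharpness.}
Fix a nonzero $\varphi\in C_c^\infty(\R^n)$, and let $\Sigma_\varepsilon\subset\R^{n+1}$ be the graph of $\varepsilon\varphi$. Its Gaussian area is $\Theta_\varepsilon=1+O(\varepsilon^2)$, and $H+P^\perp x=O(\varepsilon)$ uniformly. For $f_\varepsilon^2=G_{0,1}/\Theta_\varepsilon$, formula \eqref{gauss-form} gives $\delta_1^{\sf LSI}(f_\varepsilon)=O(\varepsilon^2)$. Since $D\varphi$ is not constant, there are $c>0$ and two balls of $\R^n$ such that the values of $P$ above the first are at distance at least $c\varepsilon$ from those above the second. The tilt term alone thus makes the left side of \eqref{stab} at least a fixed multiple of $\varepsilon^2$, for every $P_0$.\hfill$\square$

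\begin{remark}\label{rem-flat}\rm
Let $\Sigma=\R^n$ and $f\ge0$ in Steps 1--3. By \eqref{mean-w},
$$\int fG_{x_0,1}^{1/2}\ge m\int e^{-w/2}\dd\mu_2\ge m\Big(1-\frac12\int w\dd\mu_2\Big)\ge1-C\delta .$$
Thus $\|f-G_{x_0,1}^{1/2}\|_2^2\le C\delta$, which is the estimate of \cite{DEFFL}.
\end{remark}

\section{From LSI to HC: proof of Theorem \ref{thm-HC}}\label{section-4}

We use the heat flow $\partial_r\rho_r=\frac12\Delta\rho_r$ on $\Sigma$, in the manner of Otto and Villani \cite{OV}. For a probability density $\rho$ we write $\h(\rho)=-\int_\Sigma\rho\log\rho$ and $\J(\rho)=4\int_\Sigma|\nabla\sqrt\rho|^2$. Suppose that the initial probability density is bounded and has a finite second moment with respect to $d_\Sigma$. Under our volume assumption, the flow preserves these properties, $\J(\rho_r)$ is integrable on bounded time intervals, and
\begin{equation}\label{heat}
\h(\rho_b)-\h(\rho_a)=\frac12\int_a^b\J(\rho_r)\dd r,\qquad W_2(\rho_a,\rho_b)\le\frac12\int_a^b\sqrt{\J(\rho_r)}\dd r .
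\end{equation}
Here $W_2$ is the Wasserstein distance of $d_\Sigma$; see Ambrosio, Gigli and Savar\'e \cite[Sections 4 and 6]{AGS}.

Minimality gives $\Delta|x-x_0|^2=2n$, so $\frac{\mathrm d}{\mathrm dr}\int_\Sigma|x-x_0|^2\rho_r=n$. The integration by parts is justified by the bounds on $\J$ and on the second moment. Hence
\begin{equation}\label{K}
K_\rho(r):=r\int_\Sigma\rho_r\log\frac{\rho_r}{G_{x_0,r}}\qquad\text{satisfies}\qquad K_\rho'(r)=-\delta_r^{\sf LSI}(\sqrt{\rho_r})\le0\quad\text{a.e.}
\end{equation}
For a solution of mass $q\le1$ we have $K_\rho=qK_{\rho/q}+rq\log q$, which is again nonincreasing.

Multiplying $g$ by $\alpha$ and dilating $\Sigma$, we may assume that $\alpha=1$ and $\tau=1$. Then $\beta=1/\lambda$ and $t=1-\lambda$. We also normalize $\int_\Sigma e^g=1$. The logarithm of the constant in $\delta^{\sf HC}_{t,\alpha,\beta}$ is now
$$L=n\lambda\log\lambda-\frac n2(1-\lambda)\log(2\pi)=-\int_{\lambda^2}^1\Big(n+\frac n2\log(2\pi r)\Big)\frac{\mathrm dr}{2\sqrt r}.$$

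\textbf{Step 1:} \textit{comparison of the deficits.}
We may assume that $e^{\mathbf Q_tg}$ is not a.e.\ zero. Let $B$ be a bounded set of positive volume on which $\mathbf Q_tg$ is bounded. Start the heat flow at time $r=\lambda^2$ from the probability density proportional to $e^{\beta\mathbf Q_tg}\mathbf 1_B$. The definition of $\mathbf Q_t$ gives
$$\log\|e^{\mathbf Q_tg}\mathbf 1_B\|_\beta=\int_\Sigma\rho_{\lambda^2}\mathbf Q_tg+\lambda\h(\rho_{\lambda^2})\le\int_\Sigma\rho_1g+\frac{W_2^2(\rho_{\lambda^2},\rho_1)}{2(1-\lambda)}+\lambda\h(\rho_{\lambda^2}).$$
By \eqref{heat} and the Cauchy--Schwarz inequality, the middle term on the right is at most $\frac14\int_{\lambda^2}^1\sqrt r\,\J(\rho_r)\dd r$. Moreover, $\int_\Sigma\rho_1g=-\mathcal D-\h(\rho_1)$, where $\mathcal D=\int_\Sigma\rho_1\log(\rho_1/e^g)\ge0$, and
$$\h(\rho_1)-\lambda\h(\rho_{\lambda^2})=\int_{\lambda^2}^1\big(\h(\rho_r)+r\J(\rho_r)\big)\frac{\mathrm dr}{2\sqrt r}.$$
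Combining these relations, we obtain
\begin{equation}\label{HC-LSI}
\mathcal D+\int_{\lambda^2}^1\delta_r^{\sf LSI}(\sqrt{\rho_r})\frac{\mathrm dr}{2\sqrt r}\le L-\log\|e^{\mathbf Q_tg}\mathbf 1_B\|_\beta .
\end{equation}
As $B$ increases, the right side tends to $\log(1+\delta^{\sf HC}_{t,\alpha,\beta}(g))$.

Fix $\varepsilon>\delta^{\sf HC}_{t,\alpha,\beta}(g)/(1-\lambda)$. We may assume that $\varepsilon$ is small, since the left side of \eqref{stab-HC} is at most $1$. Choose $B$ so that the right side of \eqref{HC-LSI} is at most $(1-\lambda)\varepsilon$. Then there is $\sigma\in(\lambda^2,1)$ such that
\begin{equation}\label{sigma}
\mathcal D\le\varepsilon,\qquad\delta_\sigma^{\sf LSI}(\sqrt{\rho_\sigma})\le\varepsilon,\qquad\int_\sigma^1\delta_r^{\sf LSI}(\sqrt{\rho_r})\dd r\le2\varepsilon .
\end{equation}

\textbf{Step 2:} \textit{passage from time $\sigma$ to time $1$.}
Apply Theorem \ref{thm-LSI} to $\sqrt{\rho_\sigma}$ at scale $\sigma$. Write $G_r=G_{x_0,r}$, $w=\log(\rho_\sigma/G_\sigma)$ and $E=\{|w|\le1\}$. Then
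$$q:=\int_{\Sigma\setminus E}\rho_\sigma\le C\varepsilon,\qquad\int_E|w|\rho_\sigma\le C\sqrt\varepsilon .$$
For $r\ge\sigma$, split $\rho_r=\xi_r+\zeta_r$ into the solutions starting from $\rho_\sigma\mathbf 1_E$ and $\rho_\sigma\mathbf 1_{\Sigma\setminus E}$. We have $K_\rho(\sigma)=K_\xi(\sigma)+K_\zeta(\sigma)$, while convexity of $u\log u$ gives
$$K_\rho(1)\le K_\xi(1)+K_\zeta(1)-q\log q-(1-q)\log(1-q).$$
By \eqref{K} and \eqref{sigma}, $K_\rho(1)\ge K_\rho(\sigma)-2\varepsilon$ and $K_\zeta(1)\le K_\zeta(\sigma)$. Thus
\begin{equation}\label{lower}
\int_\Sigma\xi_1\log\frac{\xi_1}{G_1}=K_\xi(1)\ge K_\xi(\sigma)-C\sqrt\varepsilon\ge-C\sqrt\varepsilon .
\end{equation}

On the other hand,
$$\Big(\partial_r-\frac12\Delta\Big)G_r=\frac{|P^\perp(x-x_0)|^2}{2r^2}\,G_r\ge0,$$
so the heat semigroup applied to $G_\sigma$ stays below $G_r$. It follows that $\xi_1\le eG_1$ and
$$\int_\Sigma\xi_1\log_+\frac{\xi_1}{G_1}\le e\int_\Sigma(\xi_1-G_1)_+\le e\int_\Sigma(\xi_\sigma-G_\sigma)_+\le e\int_E|w|\rho_\sigma\le C\sqrt\varepsilon .$$
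With \eqref{lower}, this gives $\int_\Sigma\xi_1|\log(\xi_1/G_1)|\le C\sqrt\varepsilon$. Since $\min\{u,|u-1|\}\le2u|\log u|$ for $u\ge0$, the set $\Omega=\{\xi_1>G_1/2\}$ satisfies $\|\xi_1-G_1\mathbf 1_\Omega\|_1\le C\sqrt\varepsilon$. Finally, $\|\rho_1-\xi_1\|_1=q$, and $\|e^g-\rho_1\|_1\le\sqrt{2\varepsilon}$ by Pinsker's inequality. This proves \eqref{stab-HC}.\hfill$\square$

\section{Self-shrinkers: proof of Theorem \ref{thm-gap} and Corollary \ref{cor}}\label{section-5}

\subsection{Proof of Theorem \ref{thm-gap}}
Suppose that $V$ is non-planar and $\Theta(V)\le e^\varepsilon$, where $\varepsilon=10^{-3}$. Since $e^\varepsilon>1.001$, it suffices to derive a contradiction. Let $\mu=G_{0,1}\|V\|/\Theta(V)$, and denote by $\E$ and $\Var$ the mean and the variance with respect to $\mu$.

The equation $H=-P^\perp x$ gives \eqref{IBP} with $s_\mu=x$. Test it with the components of $\kappa(|x|)|x|^{2k}x$, where $\kappa$ is a nonincreasing cutoff. This gives $\E\,\kappa|x|^{2k+2}\le(n+2k)\E\,\kappa|x|^{2k}$, so all moments are finite. Thus $\mu$ is admissible and $v_\mu=0$. Since $\theta\ge1$, formula \eqref{gauss-form} yields $\delta(\mu)\le\varepsilon$.

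\textbf{Step 1:} \textit{a Poincar\'e inequality.}
For tame $\chi$, the inequality $\delta(\mu^\chi)\ge0$, together with \eqref{gauss-form}, \eqref{score} and $\theta\ge1$, gives
\begin{equation}\label{dLSI}
\Ent_\mu(\chi^2)\le2\E|\nabla\chi|^2+\varepsilon\,\E\chi^2 .
\end{equation}
If $\mu(\{\chi\ne0\})\le\frac12$, then $\Ent_\mu(\chi^2)\ge\log2\cdot\E\chi^2$ by Jensen's inequality, and hence $\E\chi^2\le3\E|\nabla\chi|^2$. Apply this to the positive and negative parts of a function minus its median. We get $\Var g\le3\E|\nabla g|^2$ for all tame $g$, scalar or vector valued. Since $\sqrt{\Var F}\le\sqrt{\E|F-g|^2}+\sqrt{\Var g}$, it follows that
\begin{equation}\label{Poinc}
\E|F-g|^2+t\,\E|\nabla g|^2\ge\frac t{3+t}\Var F\qquad\text{for all }F\in L^2(\mu),\ t>0 .
\end{equation}

\textbf{Step 2:} \textit{a thin direction.}
By \eqref{rem}, and by \eqref{Poinc} with $t/2$ in place of $t$,
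$$\varepsilon\ge\frac{\Var P}2\int_0^\infty\frac{\mathrm dt}{(1+t)^2(6+t)}=\frac{\Var P}2\Big(\frac15-\frac{\log6}{25}\Big)\ge\frac{\Var P}{16}.$$
By \eqref{moments}, $\E[x\otimes x]=\E P$. The eigenvalues $c_i$ of this matrix lie in $[0,1]$ and add up to $n$. At least $n+1$ of them are positive, because $V$ is non-planar. If $c$ is the smallest positive one, then
$$\Var P=n-\sum_ic_i^2=\sum_{c_i>0}c_i(1-c_i)\ge c\sum_{c_i>0}(1-c_i)\ge c .$$
So $0<c\le0.016$. Let $\mathbf e$ be a corresponding unit eigenvector and put $\ell(x)=\langle x,\mathbf e\rangle/\sqrt c$. Then
\begin{equation}\label{ell}
\E\ell=0,\qquad\E\ell^2=1,\qquad|\E[\ell x]|=\sqrt c\le0.127 .
\end{equation}
For every linear function $z$ and every tame $\psi:\R\to\R$, relation \eqref{IBP} gives
\begin{equation}\label{eigen}
\E\big[\psi'(z)|\nabla z|^2\big]=\E[z\psi(z)] .
\end{equation}
Following Gross \cite{Gross}, we apply \eqref{dLSI} to $|\ell|^{p/2}$, $2\le p\le4$. By \eqref{eigen},
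$$\frac{\mathrm d}{\mathrm dp}\log\|\ell\|_{L^p(\mu)}=\frac{\Ent_\mu(|\ell|^p)}{p^2\,\E|\ell|^p}\le\frac1{2(p-1)}+\frac\varepsilon{p^2}.$$
Integration over $[2,4]$ gives a bound that does not depend on $c$:
\begin{equation}\label{fourth}
\E\ell^4\le9e^\varepsilon\le9.01 .
\end{equation}

\textbf{Step 3:} \textit{two perturbations with small deficit.}
Let $\psi$ be the truncation of the identity at $\pm4$. Put
$$a=0.15,\qquad z=a\ell,\qquad\phi=\tanh(a\psi(\ell))=T(z),$$
where $T$ is the function of Proposition \ref{prop-elem}. Let $\chi_\pm=\sqrt{(1\pm\phi)/2}$, $m_\pm=\E\chi_\pm^2$ and $\mu_\pm=\mu^{\chi_\pm}$. With $\eta(u)=\frac12\sum_\pm(1\pm u)\log(1\pm u)$, formula \eqref{IMS} becomes
$$\mathcal S:=\sum_\pm m_\pm\delta(\mu_\pm)=\delta(\mu)+\frac12\E\frac{|\nabla\phi|^2}{1-\phi^2}-\E\eta(\phi)+\eta(\E\phi).$$
Since $(T')^2/(1-T^2)=T'$, relation \eqref{eigen} shows that $\E\frac{|\nabla\phi|^2}{1-\phi^2}=\E[zT(z)]$. Also $\eta(u)\le u^2$. By Proposition \ref{prop-elem}, \eqref{ell} and \eqref{fourth},
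$$|\E\phi|=|\E(T(z)-z)|\le0.6\,a^3\sqrt{9.01}<0.0061,$$
and
\begin{equation}\label{upper}
\mathcal S\le\varepsilon+\frac16\E z^4+(\E\phi)^2\le0.001+0.00077+0.00004<0.0019 .
\end{equation}

\textbf{Step 4:} \textit{a lower bound for $\mathcal S$.}
By \eqref{score}, $v_{\mu_\pm}=\pm\nabla\phi/(1\pm\phi)$, so
$$F:=\frac{v_{\mu_+}-v_{\mu_-}}2=\frac{\nabla\phi}{1-\phi^2}=a\,\nabla(\psi\circ\ell).$$
Let $g_t^\pm$ be the maps of Proposition \ref{prop-rem} for $\mu_\pm$, and put $\bar g_t=(g_t^+-g_t^-)/2$. For any two vectors $B_\pm$,
$$\sum_\pm\chi_\pm^2|B_\pm|^2\ge(1-\phi^2)\Big|\frac{B_+-B_-}2\Big|^2,$$
and $1-\phi^2\ge0.7$ because $|\phi|<0.54$. Hence \eqref{rem}, \eqref{tang} and \eqref{Poinc} give
\begin{align*}
\mathcal S&\ge\frac{0.7}2\int_0^\infty\big(\E|F-\bar g_t|^2+t\,\E|\nabla\bar g_t|^2\big)\frac{\mathrm dt}{(1+t)^2}\\
&\ge0.35\Var F\int_0^\infty\frac{t\dd t}{(1+t)^2(3+t)}=0.35\Big(\frac34\log3-\frac12\Big)\Var F\ge0.112\Var F .
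\end{align*}
To estimate $\Var F$, we use $u(u-4)_+\le u^4/108$ and $(u-4)_+\le u^2/16$ for $u\ge0$. By \eqref{eigen} and \eqref{fourth},
$$a^{-2}\E|F|^2=\E[\ell\psi(\ell)]=1-\E\big[|\ell|(|\ell|-4)_+\big]\ge1-\frac{9.01}{108}>0.91 .$$
By \eqref{IBP}, \eqref{ell} and $\E[x\otimes x]\le\Id$,
$$a^{-1}|\E F|=|\E[\psi(\ell)x]|\le\sqrt c+\|(|\ell|-4)_+\|_{L^2(\mu)}\le0.127+\frac{\sqrt{9.01}}{16}<0.32 .$$
Thus $\Var F\ge0.8a^2=0.018$ and $\mathcal S>0.002$. This contradicts \eqref{upper}.\hfill$\square$

\subsection{Proof of Corollary \ref{cor}}
(i) The cone over such a submanifold $M$ is a non-planar stationary integral cone. Its Gaussian area is $\mathrm{vol}(M)/\mathrm{vol}(\mathbb S^k)$.

(ii) A tangent cone at the point is a stationary integral cone whose Gaussian area is the density at that point, see \cite{Simon}. By Theorem \ref{thm-gap} it is planar, so the density is an integer and must equal $1$. Allard's theorem \cite{Allard} gives regularity at points of density $1$.

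(iii) By Huisken's monotonicity formula \cite{Huisken}, a tangent flow at a singular point exists, and its slice at time $-\frac12$ is an integral self-shrinker whose Gaussian area is the Gaussian density; see Ilmanen \cite{Ilmanen}. If this density were at most $1.001$, it would equal $1$ as in (ii). White's theorem \cite{White} states that points of Gaussian density $1$ are regular.\hfill$\square$

\section{Final comments}\label{section-6}

\subsection{The optimal gap}
We have not optimized the number $1.001$. The Gaussian areas of the shrinking spheres tend to $\sqrt2$ as $n\to\infty$, so the best universal constant in Theorem \ref{thm-gap} lies in $[1.001,\sqrt2]$. The results of \cite{CIMW,IW} suggest that it equals $\sqrt2$. Our perturbative argument does not reach this value.

\subsection{Other exponents}
Proposition \ref{prop-rem} uses the splitting of a Gaussian vector into independent tangential and normal parts, and is therefore tied to $p=2$. We do not know whether Theorems \ref{thm-LSI} and \ref{thm-HC} have dimension-free $L^p$-counterparts on minimal submanifolds of arbitrary codimension.

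\appendix
\section{}

\subsection{The ambient heat flow at small times}

\begin{proposition}\label{prop-small}
Let $\mu=\rho\,\mathcal H^n|_M$ be admissible. Then $\log_+\rho\in L^1(\mu)$, and the function \eqref{info} satisfies
$$\limsup_{t\to0}\Big(\mathcal I(t)+\frac n2\log(2\pi et)\Big)\le\h(\mu).$$
\end{proposition}

\begin{proof}
Let $\mu_{x,r}(B)=r^{-n}\mu(x+rB)$. For $\mu$-a.e.\ $x$, these measures converge weakly to $\rho(x)\mathcal H^n|_{T_xM}$ as $r\to0$, see \cite[\S11]{Simon}. Let
$$s^*(x)=\sup_{r>0}\frac1{\mu(B(x,r))}\int_{B(x,r)}|s_\mu|\dd\mu .$$
The centered maximal operator of a Radon measure on $\R^N$ is bounded on $L^2$, see \cite[Theorem 2.19]{Mattila}. Hence $s^*\in L^2(\mu)$.

Put $m(r)=\mu(B(x,r))$. As in the usual monotonicity formula, we test \eqref{IBP} with the components of $y\mapsto\kappa(|y-x|)(y-x)$. This gives $nm(r)-rm'(r)\le rs^*(x)m(r)$ in the sense of distributions. Thus $r^{-n}e^{rs^*(x)}m(r)$ is nondecreasing, and
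\begin{equation}\label{mono}
\mu_{x,r}(B(0,1))\ge\omega_n\rho(x)e^{-s^*(x)},\qquad0<r\le1,
\end{equation}
where $\omega_n$ is the volume of the unit ball of $\R^n$. The choice $r=1$ proves the first claim.

For the second claim we may assume that $\log\rho\in L^1(\mu)$. Writing out $p_t(X+\sqrt tZ)$, we get
$$\mathcal I(t)+\frac n2\log t=-\E\log\Lambda_t,\qquad\Lambda_t=\int e^{\langle Z,y\rangle-|y|^2/2}\dd\mu_{X,\sqrt t}(y).$$
Weak convergence gives $\liminf_{t\to0}\Lambda_t\ge\rho(X)(2\pi)^{n/2}e^{|PZ|^2/2}$ almost surely. By \eqref{mono}, for $t\le1$,
$$-\log\Lambda_t\le|Z|+\frac12-\log(\omega_n\rho(X))+s^*(X),$$
and the right side is integrable. Fatou's lemma and $\E|PZ|^2=n$ complete the proof.
\end{proof}

\subsection{Two inequalities for the hyperbolic tangent}

\begin{proposition}\label{prop-elem}
Let $T(z)=\tanh z$ for $|z|\le0.6$ and $T(z)=\pm\tanh0.6$ for $\pm z\ge0.6$. Let $\eta(u)=\frac12\sum_\pm(1\pm u)\log(1\pm u)$. Then, for all $z\in\R$,
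$$zT(z)-2\eta(T(z))\le\frac{z^4}3,\qquad|T(z)-z|\le0.6|z|^3 .$$
\end{proposition}

\begin{proof}
We may take $z\ge0$. Note that $0.5<\tanh0.6<0.54$. Let $j(z)=zT(z)-2\eta(T(z))$.

On $[0,0.6]$ we have $j(z)=2\log\cosh z-z\tanh z$. Hence $j(0)=j'(0)=0$ and $j''(z)=2z\tanh z/\cosh^2z\le2z^2$, so $j(z)\le z^4/6$. For $z\ge0.6$, the function $j$ is affine and
$$j(z)\le0.0216+0.54(z-0.6)=0.54z-0.3024 .$$
This is at most $z^4/3$, because $\max_z(0.54z-z^4/3)=0.405^{4/3}<0.3$.

Finally, $0\le z-T(z)\le z^3/3$ on $[0,0.6]$, and $0\le z-T(z)\le z-\frac12\le\frac{16}{27}z^3$ for $z\ge0.6$.
\end{proof}

\end{document}
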